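\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\opH}{H}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tor}{Tor}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\F_p}
\newcommand{\Fq}{\F_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
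\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[The Congruence Subgroup Problem for Kac--Moody Groups]{The Congruence Subgroup Problem for Kac--Moody Groups over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20G44, 20E18; Secondary 20G10, 20H05, 20J06.}

\begin{document}

\begin{abstract}
Let $U^+$ be the subgroup generated by the positive real root groups in a Kac--Moody group over $\Fq$, where $q=p^r$. The congruence subgroup problem asks whether the Mathieu--Rousseau completion of $U^+$ is its full pro-$p$ completion. Suppose that the generalized Cartan matrix is $2$-spherical, and that its off-diagonal entries have absolute value at most $M$, where $M\in\{1,2,3\}$ and $p>M$. We prove that the answer is yes whenever $q\geq (M+1)^2$, and in particular whenever $\Fq$ is not a prime field. The bound is best possible: for each smaller $q$ we construct a counterexample of rank four. The matrix need not be symmetrizable.
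\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, let $q=p^r$ be a prime power, and let $U^+$ be the subgroup generated by the positive real root groups in the minimal Kac--Moody group of type $A$ over $\Fq$ \cite{Tits87}. Mathieu \cite{Mat88,Mat89} and Rousseau \cite{Rou} attached to $A$ a pro-unipotent group scheme $U$, often denoted $\mathfrak{U}^{ma+}$, for which $U(\Fq)$ is a pro-$p$ group containing $U^+$. The intersections of $U^+$ with the open subgroups of $U(\Fq)$ are the \emph{congruence subgroups} of $U^+$. For the group $SL_n(\Fq[t,t^{-1}])$, they are the subgroups that contain the kernel of reduction modulo some power of $t$. If $\wh{U}$ denotes the pro-$p$ completion of $U^+$, then there is a natural homomorphism
\[
\theta:\wh{U}\longrightarrow U(\Fq),
\]
and the \emph{congruence subgroup problem} asks whether $\theta$ is injective. Capdeboscq and Rumynin \cite{CRu} used $\wh{U}$ to build a locally pro-$p$-complete Kac--Moody group, and the kernel of $\theta$ measures the difference between their completion and that of Mathieu and Rousseau; see also \cite[\S 2]{Rum}.

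Set $M_A=\max_{i\neq j}\abs{a_{ij}}$. When $p>M_A$, the map $\theta$ is surjective and $U(\Fq)$ is topologically finitely generated \cite{Rou,CRe}, whereas Marquis \cite{Mar19} showed that surjectivity can fail for smaller primes. It is well known that for $p>M_A$ the map $\theta$ can be injective only if $A$ is \emph{$2$-spherical}, meaning that $a_{ij}a_{ji}\leq 3$ for all $i\neq j$. Otherwise $U^+$ retracts onto the corresponding group for an infinite root system of rank two, and so has an infinite elementary abelian quotient. In $2$-spherical untwisted affine type, $\theta$ is controlled by the theorems of Bass, Milnor, and Serre \cite{BMS} and of Matsumoto \cite{Mats}, a connection that is exploited in \cite{CLR}. These arithmetic methods require a global field. As far as we know, the problem had not been decided for any $2$-spherical matrix of indefinite type.

In this paper we show that for $2$-spherical $A$ and $p>M_A$, the map $\theta$ is an isomorphism unless $q\in\{2,3,5,7,11,13\}$, and that each of these six fields really is an exception for some $A$. The proof determines the degrees in which the second cohomology of $U$ can be nonzero, and carries this information first to the Frobenius kernel $U_1$ and then to $U(\Fq)$.

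Three aspects of the result should be pointed out. First, the condition on $q$ does not depend on the rank, and $A$ need not be symmetrizable. For instance, $\theta$ is an isomorphism in type $E_{10}$ for all $q\geq 3$. Second, the counterexamples are explicit, and those over $\F_2$ and $\F_3$ are simply laced. Third, the tools come from the cohomology of finite groups of Lie type. We use the description of the module induced from the group of rational points that was given by Bendel, Nakano, and Pillen \cite[Proposition 2.4]{BNP12} and applied to second cohomology in \cite[\S 2]{UGA}. As in \cite{BNP07} and \cite[\S 3]{UGA}, we control the cohomology of a Frobenius kernel by locating its socle and then examining the weights just above it.

\subsection{Notation, Outline, and Main Results}

From now on $A$ is $2$-spherical, and $k$ is an algebraic closure of $\Fp$. Let $Q=\bigoplus_{i\in I}\Z\alpha_i$ be the root lattice, $Q_+$ its positive cone, and $W$ the Weyl group. Our convention is that $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. For $J\subseteq I$ put $Q_J=\bigoplus_{j\in J}\Z\alpha_j$. The \emph{support} of $\beta=\sum n_i\alpha_i\in Q_+$ is $\{i:n_i\neq 0\}$, and its \emph{height} is $\sum n_i$. We call $\beta$ \emph{wide} if its support has at least three elements. The Serre relation $(\ad e_i)^{1-a_{ij}}e_j=0$ has degree $\gamma_{ij}=(1-a_{ij})\alpha_i+\alpha_j$. Let $N_A$ be the largest among $M_A+1$ and the numbers
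\[
-\langle\gamma_{ij},\alpha_l^\vee\rangle=(1+\abs{a_{ij}})\abs{a_{li}}+\abs{a_{lj}},\qquad i,j,l\in I\text{ distinct}.
\]
If $M\geq 1$ and $M_A\leq M$, then $N_A<(M+1)^2$. In particular, $p>M_A$ implies $p^2>N_A$.

Cohomology is rational for group schemes and continuous for profinite groups. The groups $\opH^n(U,k)$ and $\opH^n(U_1,k)$ are graded by $Q_+$, and the divided powers $e_i^{(m)}$ of the Chevalley generators act on $\opH^n(U_1,k)$. For $J\subseteq I$, the subgroup scheme of $U$ attached to the submatrix $(a_{ij})_{i,j\in J}$ is denoted $U_J$.

Section \ref{section:scheme} deals with the group scheme $U$. From the Demazure character formula of Kumar and Mathieu we deduce the following statement, which holds for every prime.

\begin{theorem}\label{theorem:scheme}
The algebra $\Dist(U)$ is the colimit of its subalgebras $\Dist(U_J)$ with $\abs{J}\leq 2$. Consequently $\opH^2(U,k)$ is zero in every wide degree.
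\end{theorem}

In Section \ref{section:kernel} we turn to $U_1$. Its second cohomology does not vanish in wide degrees, but the classes in those degrees are detected by the operators $e_i^{(p)}$.

\begin{theorem}\label{theorem:kernel}
Suppose $p>M_A$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The space $\opH^1(U_1,k)$ has a basis $\{\xi_i:i\in I\}$ with $\xi_i$ of degree $\alpha_i$.
\item Let $x\in\opH^2(U_1,k)$ be a sum of classes of wide degree. If $e_i^{(p)}x=0$ for all $i$, then $x=0$.
\item Let $x$ be a sum of such classes, and suppose $p>N_A$. If $\sum_i\xi_i\cup e_i^{(p)}x=0$, then $x=0$.
\end{enumerate}
\end{theorem}

In Section \ref{section:Lang} we compute the cohomology of $U(\Fq)$ by a filtered complex, in which the operators $e_i^{(p)}$ appear in the first differential. This gives a detection theorem.

\begin{theorem}\label{theorem:detection}
Suppose $p>M_A$. Then the restriction map
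\[
\opH^n(U(\Fq),\Fp)\longrightarrow\prod_{\abs{J}\leq n}\opH^n(U_J(\Fq),\Fp)
\]
is injective for $n=1$. If $q>N_A$, then it is also injective for $n=2$.
\end{theorem}

Our main theorem is derived from it in Section \ref{subsection:proofCSP}.

\begin{theorem}\label{theorem:CSP}
Suppose $p>M_A$ and $q>N_A$; the second condition is automatic if $q\neq p$. Then $\theta:\wh{U}\to U(\Fq)$ is an isomorphism. Thus every normal subgroup of $p$-power index in $U^+$ is a congruence subgroup.
\end{theorem}

Section \ref{section:small} concerns small prime fields. Given integers $1\leq a,b\leq 3$ and $0\leq c\leq 3$, consider the $2$-spherical matrix
\[
A(a,b,c)=\begin{pmatrix}2&-c&-1&0\\-\min(c,1)&2&-1&-1\\-a&-b&2&-1\\0&-1&-1&2\end{pmatrix}.
\]

\begin{theorem}\label{theorem:failure}
Let $A=A(a,b,c)$, and suppose $q=p=(c+1)a+b$. Then $p>M_A$, and $\theta$ is surjective but not injective.
\end{theorem}

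\begin{table}[htbp]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lcccccc}
\hline
$p$ & $2$ & $3$ & $5$ & $7$ & $11$ & $13$\\
\hline
$(a,b,c)$ & $(1,1,0)$ & $(1,1,1)$ & $(2,1,1)$ & $(2,1,2)$ & $(3,2,2)$ & $(3,1,3)$\\
$M_A$ & $1$ & $1$ & $2$ & $2$ & $3$ & $3$\\
\hline
\end{tabular}
\medskip
\caption{Matrices $A(a,b,c)$ for which $\theta$ is not injective over $\Fp$.}\label{table:failure}
\end{table}

The two results together locate the exact threshold.

\begin{corollary}\label{corollary:sharp}
Let $M\in\{1,2,3\}$, and let $q$ be a power of a prime $p>M$. Then $\theta$ is an isomorphism for every $2$-spherical $A$ with $M_A\leq M$ if and only if $q\geq(M+1)^2$.
\end{corollary}

We do not settle the problem for $p\leq M_A$, nor for each individual matrix over the six exceptional fields. These questions are recorded in Section \ref{subsection:open}.

\section{Second cohomology for the group scheme \texorpdfstring{$U$}{U}}\label{section:scheme}

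We start by recalling the structure of $U$. We then realize the colimit in Theorem \ref{theorem:scheme}, one degree at a time, inside an integrable highest weight module, and bound the size of that module.

\subsection{Background}\label{subsection:background}

References for the next two paragraphs are \cite{Mat89}, \cite[\S\S 2--3]{Rou}, and \cite[Chapter 8]{Mar18}. The complex Kac--Moody algebra of type $A$ is taken to be the one defined by the Serre relations. Let $D$ be obtained by extending scalars to $k$ in the subring of its enveloping algebra generated by the $e_i^{(m)}$. Then $D$ is a $Q_+$-graded Hopf algebra, $k[U]$ is its graded dual, and $D=\Dist(U)$. The group $U$ is an inverse limit of smooth connected unipotent groups defined over $\Fp$. The degrees occurring in its Lie algebra $\fn\subset D$ are the positive roots. For $J\subseteq I$ one has $U=U^J\rtimes U_J$, where $D_J=\Dist(U_J)$ is the part of $D$ with degrees in $Q_J$, and $U^J$ corresponds to the positive roots outside $Q_J$.

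Fix a split torus $T$ whose character group $X$ contains $Q$, with coroots $\alpha_i^\vee$ such that the map $X\to\Z^I$ they define is onto. Set $B=T\ltimes U$ and $B_J=T\ltimes U_J$. For $\abs{J}\leq 2$, the group $B_J$ is a Borel subgroup of a connected reductive group $G_J$ with simple roots $\{\alpha_j:j\in J\}$. Its action on $U^J$ extends to $G_J$, and we put $P_J=G_J\ltimes U^J$. We write $G_i$ and $P_i$ when $J=\{i\}$. The action of $G_i$ on $U_{\{i,j\}}\cap U^{\{i\}}$ is the same in $P_i$ as in $G_{\{i,j\}}$.

A function or cohomology class has \emph{degree} $\beta$ if it has $T$-weight $-\beta$. Thus $\opH^n(U,k)_\beta=\opH^n(B,k_\beta)$, where $k_\beta$ is the one-dimensional module of weight $\beta$. The Hochschild complex shows that $\opH^n(U,k)$ is the graded dual of $\Tor^D_n(k,k)$. It also shows that the parts of $\opH^n(U,k)$ and $\opH^n(U_1,k)$ with degrees in $Q_J$ are $\opH^n(U_J,k)$ and $\opH^n(U_{J,1},k)$, where $U_{J,1}$ is the Frobenius kernel of $U_J$. In a fixed degree these complexes agree with those of a finite-dimensional quotient of $U$, so the results of \cite[Part I]{Jan} apply.

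For a word $\bi=(i_1,\dots,i_n)$ in $I$, let $Z_\bi=P_{i_1}\times^B\cdots\times^BP_{i_n}/B$ be the Bott--Samelson variety over $k$. For $\lambda\in X$, let $\mathcal{L}(\lambda)$ be the line bundle on $Z_\bi$ whose sections are the functions $f$ on $P_{i_1}\times\dots\times P_{i_n}$ with
\[
f(g_1b_1,\,b_1^{-1}g_2b_2,\dots,b_{n-1}^{-1}g_nb_n)=\lambda(b_n)f(g_1,\dots,g_n)\qquad(b_m\in B).
\]
We need the following theorem. It is due to Kumar \cite[Chapter VIII]{Kum} in characteristic zero and to Mathieu \cite{Mat88,Mat89} in all characteristics, and it is valid for every generalized Cartan matrix.

\begin{theorem}[Kumar, Mathieu]\label{theorem:Demazure}
Let $\lambda\in X$ be dominant, and let $\bi$ be a reduced word for $w\in W$. Then $\mathcal{L}(\lambda)$ has no higher cohomology, and $\opH^0(Z_\bi,\mathcal{L}(\lambda))^*$ has the same character as the Demazure submodule attached to $w$ in the maximal integrable complex module of highest weight $\lambda$.
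\end{theorem}

That complex module is a quotient of a Verma module. Hence the weight $\lambda-\beta$ has multiplicity at most $\dim D_\beta$ in $\opH^0(Z_\bi,\mathcal{L}(\lambda))^*$.

\subsection{A highest weight module for the colimit}

Let $\cF^+$ be the free product of the algebras $D_{\{i\}}$, $i\in I$. For $\abs{J}\leq 2$, let $\cF_J^+\subseteq\cF^+$ be the free product of the factors indexed by $J$, and let $\cI_J^+$ be the kernel of the surjection $\cF_J^+\to D_J$. The colimit in Theorem \ref{theorem:scheme} is $\wt{D}=\cF^+/\cI^+$, where $\cI^+$ is the ideal generated by the $\cI_J^+$. Let $\cF^-$, $\cF_J^-$, $\cI_J^-$, $\cI^-$, and $D_J^-$ be the same objects with the generators $f_i^{(n)}$ in place of $e_i^{(n)}$.

\begin{lemma}\label{lemma:module}
Let $\lambda\in X$ be dominant. There is a $T$-module $V$ with finite-dimensional weight spaces, carrying compatible rational actions of the groups $G_J$, $\abs{J}\leq 2$, such that:
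\begin{enumerate}[label=\textup{(\alph*)}]
\item $V=\cF^-v$ for a vector $v$ of weight $\lambda$ that is fixed by each $U_J$;
\item $\dim V_{\lambda-\beta}=\dim\wt{D}_\beta$ whenever every $\langle\lambda,\alpha_i^\vee\rangle$ is at least the height of $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the following rules, in which $x$ is a vector of weight $\mu$ and $i\neq j$:
\begin{equation}\label{eq:commutation}
e_i^{(m)}f_j^{(n)}x=f_j^{(n)}e_i^{(m)}x,\qquad
e_i^{(m)}f_i^{(n)}x=\sum_{t=0}^{\min(m,n)}\binom{\langle\mu,\alpha_i^\vee\rangle+m-n}{t}f_i^{(n-t)}e_i^{(m-t)}x.
\end{equation}
In characteristic zero, the free algebra on the $f_i$ is a Verma module of highest weight $\lambda$ for the Lie algebra defined without the Serre relations \cite[Theorem 1.2]{Kac}. The rules \eqref{eq:commutation} hold there, so the $e_i^{(m)}$ preserve the lattice spanned by the monomials in the $f_i^{(n)}$. Reducing modulo $p$, we get an action of $\cF^+$ on the free module $\cF^-v$ that obeys \eqref{eq:commutation}, with $e_i^{(m)}v=0$ for $m>0$.

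Let $i\in J$, let $\rho\in\cI_J^-$ be homogeneous, and fix $\mu\in X$ and $m\geq 0$. Repeated use of \eqref{eq:commutation} produces elements $\rho_t\in\cF_J^-$ with $e_i^{(m)}\rho x=\sum_t\rho_te_i^{(t)}x$ for all $x$ of weight $\mu$. The same identity holds for the generator of $\Dist(G_J)\otimes_{\Dist(T)}k_\mu\cong D_J^-\otimes D_J$. There the left side is zero, so each $\rho_t$ lies in $\cI_J^-$. For $i\notin J$, the operator $e_i^{(m)}$ commutes with $\rho$. Therefore $\cF^+$ preserves $\cI^-v$, and it acts on $V'=\cF^-v/\cI^-v$.

In the same way, for homogeneous $\rho\in\cI_J^+$ and any $i$ one has $\rho f_i^{(n)}x=\sum_tf_i^{(t)}\rho_tx$ with $\rho_t\in\cI_J^+$. Since $\cI_J^+v=0$, induction on the length of a monomial shows that $\cI_J^+V'=0$. The multiplication in $\Dist(G_J)=D_J^-\otimes\Dist(T)\otimes D_J$ is determined by that of the three factors, the grading, and \eqref{eq:commutation}. Hence $V'$ is a $\Dist(G_J)$-module.

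By \eqref{eq:commutation}, the span of the vectors $f_i^{(n)}v$ with $i\in I$ and $n>\langle\lambda,\alpha_i^\vee\rangle$ is stable under $\cF^+$. So is the $\cF^-$-submodule that they generate. Let $V$ be the quotient of $V'$ by this submodule. Then (a) and (b) will hold once the actions are shown to be rational.

Since $(\ad f_i^{(t)})f_j^{(m)}=0$ for $t>m\abs{a_{ij}}$, we have $f_i^{(n)}f_j^{(m)}\in\sum_{t\leq m\abs{a_{ij}}}D^-_{\{i,j\}}f_i^{(n-t)}$. By induction, each vector of $V$ is killed by $f_i^{(n)}$ for all large $n$. Thus $\Dist(G_i)$ acts locally finitely. The $\Dist(G_J)$-submodule generated by a weight vector therefore has a set of weights that is stable under the Weyl group of $G_J$. This set is bounded above in one coset of $Q_J$, so it is finite. Hence $\Dist(G_J)$ acts locally finitely, and $V$ is a rational $G_J$-module by \cite[II.1.20]{Jan}.
\end{proof}

\begin{lemma}\label{lemma:bound}
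The module $V$ satisfies $\dim V_{\lambda-\beta}\leq\dim D_\beta$ for all $\beta\in Q_+$.
\end{lemma}

\begin{proof}
Let $\cB\subseteq GL(V)\times B(k)$ be generated by the diagonal images of $T(k)$ and the simple root groups. It contains the diagonal image of $B_J(k)$ for $\abs{J}\leq 2$. Let $\cR_i\subseteq\cB$ be generated by the images of the groups $(U_{\{i,j\}}\cap U^{\{i\}})(k)$, $j\neq i$. Embed $G_i(k)$ diagonally in $GL(V)\times P_i(k)$. It normalizes each of the groups generating $\cR_i$, because in both coordinates the conjugation takes place in $G_{\{i,j\}}$. So $\cP_i=G_i(k)\cR_i$ is a group containing $\cB$. An element of $\cP_i$ whose second coordinate lies in $B(k)$ belongs to $\cB$.

For a word $\bi$, let $V_\bi$ be the span of $G_{i_1}(k)\cdots G_{i_n}(k)v$. The natural map
\[
\pi:G_{i_1}\times\dots\times G_{i_n}\longrightarrow Z_\bi
\]
is a composite of torsors under Borel subgroups of the $G_{i_m}$, so it is smooth and surjective. Suppose $\pi(g)=\pi(g')$ for $k$-points $g$ and $g'$. Then $g'_m=b_{m-1}^{-1}g_mb_m$ for some $b_m\in B(k)$, with $b_0=1$. Put $\tilde b_0=1$ and $\tilde b_m=g_m^{-1}\tilde b_{m-1}g'_m$. Inductively, $\tilde b_m$ lies in $\cP_{i_m}$ and has second coordinate $b_m$, so it lies in $\cB$. It follows that
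\[
g'_1\cdots g'_nv=g_1\cdots g_n\tilde b_nv=\lambda(b_n)\,g_1\cdots g_nv.
\]
For $\eta\in V_\bi^*$, regard $g\mapsto\eta(g_1\cdots g_nv)$ as a section of $\pi^*\mathcal{L}(\lambda)$. The last formula says that its two pullbacks to the fibre product of $\pi$ with itself agree on $k$-points. This fibre product is reduced, so the section descends to $Z_\bi$. We obtain a $T$-equivariant injection $V_\bi^*\to\opH^0(Z_\bi,\mathcal{L}(\lambda))$.

The operations $N\mapsto\operatorname{span}(G_i(k)N)$ preserve the class of $\cB$-stable subspaces of $V$, and they are idempotent. They also satisfy the braid relations: by the Bruhat decomposition, both sides of the relation for $J=\{i,j\}$ send $N$ to the span of $G_J(k)N$. So every $V_\bi$ equals $V_{\bi'}$ for some reduced word $\bi'$. The subspaces $V_\bi$ form a directed family with union $V$, and hence $V_{\lambda-\beta}\subseteq V_\bi$ for a single reduced word $\bi$. Theorem \ref{theorem:Demazure} now gives the bound.
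\end{proof}

\subsection{Proof of Theorem \ref{theorem:scheme}}

\begin{proof}[Proof of Theorem \ref{theorem:scheme}]
Given $\beta$, choose $\lambda$ as in Lemma \ref{lemma:module}(b). Lemma \ref{lemma:bound} gives $\dim\wt{D}_\beta\leq\dim D_\beta$, so the surjection $\wt{D}\to D$ is an isomorphism. Thus $D$ has a homogeneous presentation in which no relation has wide degree. For a connected graded algebra, $\Tor_2(k,k)$ is a graded subquotient of the span of any set of homogeneous defining relations. This proves the second assertion.
\end{proof}

The Frobenius morphism $\Fr:U\to U$ identifies $U/U_1$ with $U$, and the induced endomorphism of $D$ sends $e_i^{(pn)}$ to $e_i^{(n)}$.

\begin{corollary}\label{corollary:splitting}
Suppose $p>M_A$. There is an algebra homomorphism $\phi:D\to D$ with $\phi(e_i^{(n)})=e_i^{(pn)}$ for all $i$ and $n$. The inflation maps $\opH^n(U/U_1,k)\to\opH^n(U,k)$ are injective.
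\end{corollary}

\begin{proof}
For the algebras $D_J$ of finite type, $\phi$ is the reduction modulo $p$ of Lusztig's splitting of the quantum Frobenius map \cite[Theorem 35.1.8]{Lus}; see also \cite{GK}. These maps glue by Theorem \ref{theorem:scheme}. As $\Fr\circ\phi$ is the identity, $\Fr$ induces a surjection on $\Tor^D_n(k,k)$.
\end{proof}

\section{Cohomology for the Frobenius kernel \texorpdfstring{$U_1$}{U1}}\label{section:kernel}

Assume throughout this section that $p>M_A$. The algebra $D$ is generated by the elements $e_i^{(p^m)}$, and $U_1$ acts trivially on its own cohomology. So a class in $\opH^n(U_1,k)$ is $U$-invariant exactly when it is killed by all $e_i^{(p^m)}$ with $m\geq 1$. Such an operator lowers degrees by $p^m\alpha_i$. We also use Hochschild's $B$-equivariant exact sequence \cite[I.9.19]{Jan}
\begin{equation}\label{eq:Hochschild}
0\to\opH^1(U_1,k)\to\opH^1(\fn,k)\to(\fn^*)^{(1)}\to\opH^2(U_1,k)\to\opH^2(\fn,k),
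\end{equation}
in which all duals are graded duals, and its analogue for each $U_J$.

\subsection{Degrees with small support}

\begin{lemma}\label{lemma:ranktwo}
Let $\abs{J}\leq 2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The space $\opH^1(U_{J,1},k)$ has a basis $\{\xi_i:i\in J\}$ with $\xi_i$ of degree $\alpha_i$.
\item Every degree of $\opH^2(U_{J,1},k)$ outside $pQ$ has the form $\gamma_{ij}$ with $J=\{i,j\}$.
\item The classes in $\opH^2(U_{J,1},k)$ that have degrees in $pQ$ and are killed by all $e_i^{(p)}$, $i\in J$, form a space with basis $\{y_i:i\in J\}$. Here $y_i$ spans $\opH^2(U_{\{i\},1},k)$ and has degree $p\alpha_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the case $J=\{i,j\}$ needs comment. The nonzero Chevalley structure constants have absolute value at most $M_A<p$, so $e_i$ and $e_j$ generate the Lie algebra $\fn_J$ of $U_J$.

We check that the Serre relations define $\fn_J$. Label the indices so that $\abs{a_{ji}}\leq 1$, and put $m=\abs{a_{ij}}$. In the Lie algebra defined by these relations, the ideal generated by $e_j$ has codimension one, and it is generated as a Lie algebra by the elements $b_t=(\ad e_i)^te_j$, $0\leq t\leq m$. Applying $\ad e_i$ repeatedly to $[b_0,b_1]=0$ gives
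\[
[b_0,b_2]=0,\qquad[b_1,b_2]+[b_0,b_3]=0,\qquad 2[b_1,b_3]=0,\qquad 2[b_2,b_3]=0.
\]
For $m\leq 2$ the ideal is therefore abelian. For $m=3$ we have $p\geq 5$, and the ideal is spanned by the $b_t$ and the element $[b_0,b_3]=-[b_1,b_2]$, which commutes with all of them. For $m=0,1,2,3$ the dimension of the Lie algebra is thus at most $2,3,4,6$, which is $\dim\fn_J$.

So $\opH^1(\fn_J,k)$ has basis $\xi_i,\xi_j$, and $\opH^2(\fn_J,k)$ lives in the degrees $\gamma_{ij}$ and $\gamma_{ji}$, which are not in $pQ$. The classes $\xi_i,\xi_j$ come from homomorphisms $U_J\to\mathbb{G}_a$. Now \eqref{eq:Hochschild} gives (a) and (b), and identifies the part of $\opH^2(U_{J,1},k)$ with degrees in $pQ$ with $(\fn_J^*)^{(1)}$. On this module $e_i^{(p)}$ acts as $e_i$ acts on $\fn_J^*$. A functional killed by $e_i$ and $e_j$ vanishes on $[\fn_J,\fn_J]$, and (c) follows.
\end{proof}

\begin{lemma}\label{lemma:string}
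Let $i,j,l\in I$ be distinct. If $\opH^2(U_1,k)$ is nonzero in degree $\gamma_{ij}+n\alpha_l$, then $n\leq N_A$.
\end{lemma}

\begin{proof}
Put $\gamma=\gamma_{ij}$ and $N=-\langle\gamma,\alpha_l^\vee\rangle\leq N_A$. The degree $\gamma+n\alpha_l$ is not in $pQ$, so by \eqref{eq:Hochschild} it is a sum of two positive roots. If neither is $\alpha_l$, then $s_l(\gamma+n\alpha_l)=\gamma+(N-n)\alpha_l$ lies in $Q_+$, and $n\leq N$. Otherwise $\gamma+(n-1)\alpha_l$ is a positive root, and so is its reflection $\gamma+(N-n+1)\alpha_l$. Since $\gamma$ is not a root, we again get $n\leq N$.
\end{proof}

\begin{lemma}\label{lemma:linear}
Let $\abs{J}\leq 2$ and $l\notin J$, and let $S$ be the $U_J$-module $\bigoplus_{\nu\in Q_J}\fn_{\alpha_l+\nu}$. The parts of $\opH^n(U,k)$ and $\opH^n(U_1,k)$ with degrees in $\alpha_l+Q_J$ are isomorphic to $\opH^{n-1}(U_J,S^*)$ and $\opH^{n-1}(U_{J,1},S^*)$, respectively. The second isomorphism respects the actions of $U_J$ and of $\opH^\bullet(U_{J,1},k)$.
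\end{lemma}

\begin{proof}
In these degrees, the normalized Hochschild complex of $U^J$, or of its Frobenius kernel, consists of $S^*$ in cohomological degree one. So in these degrees the Lyndon--Hochschild--Serre spectral sequences for $U=U^J\rtimes U_J$ and for its Frobenius kernel have a single nonzero row.
\end{proof}

\subsection{The socles of first and second cohomology}

\begin{proposition}\label{proposition:H1}
The classes $\xi_i$, $i\in I$, form a basis of $\opH^1(U_1,k)$. Hence $U$ acts trivially on this space, and the $e_i$ generate the algebra $\Dist(U_1)$.
\end{proposition}

\begin{proof}
By Corollary \ref{corollary:splitting} and the five-term exact sequence, $\opH^1(U,k)\to\opH^1(U_1,k)^U$ is onto. The degrees of $\opH^1(U,k)$ are among the $p^m\alpha_i$. By Lemma \ref{lemma:ranktwo}(a), the $\xi_i$ therefore span $\opH^1(U_1,k)^U$.

If the $\xi_i$ do not span $\opH^1(U_1,k)$, choose a homogeneous class $x$ of least height outside their span. It is not invariant, so some $e_l^{(p^m)}x$ is nonzero, and by minimality this is a multiple of some $\xi_i$. Then $x$ has degree $\alpha_i+p^m\alpha_l$, which contradicts Lemma \ref{lemma:ranktwo}(a).
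\end{proof}

\begin{proposition}\label{proposition:socle}
The space $\opH^2(U_1,k)^U$ is zero in every wide degree.
\end{proposition}

\begin{proof}
Suppose it is nonzero in the wide degree $\beta$, and consider the spectral sequence
\[
E_2^{a,b}=\opH^a(U/U_1,\opH^b(U_1,k))\Rightarrow\opH^{a+b}(U,k).
\]
In degree $\beta$ we have $E_\infty^{0,2}=0$ by Theorem \ref{theorem:scheme}. All differentials into the bottom row vanish by Corollary \ref{corollary:splitting}. Hence $d_2:E_2^{0,2}\to E_2^{2,1}$ is injective in degree $\beta$. By Proposition \ref{proposition:H1} and Theorem \ref{theorem:scheme}, the degrees of $E_2^{2,1}=\opH^2(U/U_1,k)\otimes\opH^1(U_1,k)$ have the form $p\nu+\alpha_l$ with $\nu$ not wide. So $\beta\in\alpha_l+Q_J$ for some $J$ with $\abs{J}=2$ and some $l\notin J$.

Apply Lemma \ref{lemma:linear}. For $n=1$ it gives $(S^*)^{U_{J,1}}=k\xi_l$, so there is an exact sequence
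\[
\opH^1(U_J,S^*)\to\opH^1(U_{J,1},S^*)^{U_J}\to\opH^2(U_J/U_{J,1},k\xi_l)\to\opH^2(U_J,S^*).
\]
The first term vanishes in degree $\beta$ by Lemma \ref{lemma:linear} and Theorem \ref{theorem:scheme}, while the second does not. It remains to show that the last arrow is injective.

That arrow is dual to the map $\Tor_2^{D_J}(k,S)\to\Tor_2^{D_J}(k,k)$ induced by $\Fr:D_J\to D_J$ and $\xi_l:S\to k$. For $i\in J$ and $n\geq 1$, the operator $e_i^{(pn)}$ kills $e_l\in S$, because $p>\abs{a_{il}}$. So $\phi$ and the map $k\to S$, $1\mapsto e_l$, induce a map on $\Tor_2$ in the opposite direction. It is a right inverse of the previous one, which proves the injectivity.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:kernel}}

\begin{proof}[Proof of Theorem \ref{theorem:kernel}]
Part (a) is Proposition \ref{proposition:H1}.

For (b), let $Y\subseteq\opH^2(U_1,k)$ be the common kernel of the $e_i^{(p)}$. Let $U_2$ be the second Frobenius kernel. By Proposition \ref{proposition:H1}, the images of the $e_i^{(p)}$ generate $\Dist(U_2/U_1)$. Thus $Y=\opH^2(U_1,k)^{U_2}$, and this is a graded $U$-submodule.

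Suppose $Y$ has a nonzero element of wide degree, and choose one, $x$, of least height. By Proposition \ref{proposition:socle}, $y=e_l^{(p^m)}x$ is nonzero for some $l$ and some $m\geq 2$. Since $y\in Y$, its degree is not wide. So the support of this degree consists of two indices different from $l$. By Lemma \ref{lemma:ranktwo}(b) and (c), the degree of $y$ is some $\gamma_{ij}$. Lemma \ref{lemma:string} now gives $p^2\leq p^m\leq N_A$, a contradiction.

For (c), write $\opH^2(U_1,k)=Y'\oplus Y''$, where $Y'$ is the part with degrees in $pQ$ and $Y''$ is the remaining part. Both are $U$-submodules. Suppose $Y''$ had a nonzero element of wide degree. As before, one of least height would be sent by some $e_l^{(p^m)}$, $m\geq 1$, to a nonzero class of degree $\gamma_{ij}$ with $l\neq i,j$. Lemma \ref{lemma:string} would then give $p\leq N_A$. So all classes of wide degree lie in $Y'$. By (b), it is now enough to prove that the cup product
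\[
\opH^1(U_1,k)\otimes Y'\longrightarrow\opH^3(U_1,k)
\]
is injective.

Its kernel is a graded $U$-submodule. If the kernel is nonzero, it contains a nonzero homogeneous invariant. By Proposition \ref{proposition:socle} and Lemma \ref{lemma:ranktwo}(c), the invariants of $\opH^1(U_1,k)\otimes Y'$ are spanned by the elements $\xi_l\otimes y_i$, and these have distinct degrees. So we need only check that $\xi_l\cup y_i\neq 0$.

Recall that $\Dist(U_{\{i\},1})=k[e_i]/(e_i^p)$. For a module $N$ over this algebra, multiplication by $y_i$ from $\opH^0$ to $\opH^2$ has kernel $e_i^{p-1}N$, and from $\opH^1$ to $\opH^3$ it is bijective. Taking $N=k$ settles the case $l=i$. For $l\neq i$, use Lemma \ref{lemma:linear} with $J=\{i\}$ and take $N=S^*$. Here $\dim S=\abs{a_{il}}+1\leq N_A<p$, so $e_i^{p-1}S^*=0$ and $\xi_l\cup y_i\neq 0$.
\end{proof}

\section{Comparing algebraic and pro-\texorpdfstring{$p$}{p} group cohomology}\label{section:Lang}

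The construction in this section will also be applied to an extension of $U$, so we give it in slightly greater generality. By a \emph{graded unipotent group} we mean an inverse limit $H$ of smooth connected unipotent groups with $T$-action, along surjective equivariant maps and with everything defined over $\Fp$, such that $k[H]$ has degrees in $Q_+$ and degree zero part $k$.

\subsection{A filtered complex}\label{subsection:complex}

Let $H$ be a graded unipotent group. Set $\bH=H^r$, with factors indexed by $\Z/r\Z$, and define $F:\bH\to\bH$ by $F(u)_s=\Fr(u_{s-1})$. The fixed point group $\bH^F$ is isomorphic to $H(\Fq)$, and the kernel of $F$ is $\bH_1=(H_1)^r$. Let $C^n$ be the space of regular functions $c(x;u_1,\dots,u_n)$ on $\bH^{n+1}$, and define
\begin{equation}\label{eq:differential}
\begin{split}
(dc)(x;u_1,\dots,u_{n+1})={}&c(F(u_1)^{-1}xu_1;u_2,\dots,u_{n+1})\\
&+\sum_{m=1}^n(-1)^mc(x;u_1,\dots,u_mu_{m+1},\dots,u_{n+1})\\
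&+(-1)^{n+1}c(x;u_1,\dots,u_n).
\end{split}
\end{equation}

\begin{lemma}\label{lemma:Lang}
There is an isomorphism $\opH^\bullet(C,d)\cong\opH^\bullet(H(\Fq),k)$, natural in $H$.
\end{lemma}

\begin{proof}
Both sides are direct limits over the finite-dimensional quotients of $H$, so we may take $H$ to be finite-dimensional. By the Lang--Steinberg theorem, $g\mapsto F(g)^{-1}g$ induces an isomorphism $\bH^F\backslash\bH\cong\bH$. Hence $\ind_{\bH^F}^{\bH}k$ is $k[\bH]$ with the action $(uf)(x)=f(F(u)^{-1}xu)$, and $(C,d)$ is its Hochschild complex. The quotient is affine, so the claim follows from \cite[I.4.6, I.5.13]{Jan}.
\end{proof}

Grade $k[\bH]$ by $Q_+$ using the diagonal action of $T$. Give a cochain of degree $\beta_0$ in $x$ and of total degree $\beta_1$ in $u_1,\dots,u_n$ the degree $p\beta_0+\beta_1$. For $f\in k[\bH]$, write $f(yu)=\sum_{m\geq 0}f_m(y,u)$, where $f_m$ has height $m$ in the variable $u$; thus $f_0(y,u)=f(y)$. Apply this expansion to the first term of \eqref{eq:differential}, with $y=F(u_1)^{-1}x$ and $u=u_1$, and include the other terms in $d_0$. This gives a decomposition
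\[
d=d_0+d_1+d_2+\cdots.
\]
Pullback by $F$ multiplies degrees by $p$, so $d_m$ lowers heights by exactly $(p-1)m$. Each $d_m$ preserves the support of the degree. In particular $(C,d)$ is the direct sum of subcomplexes $C_J$, $J\subseteq I$, where $C_J$ is spanned by the cochains whose degree has support exactly $J$.

For $H=U$, let $\xi_{i,s}:\bH\to\mathbb{G}_a$ be the homomorphism of degree $\alpha_i$ dual to $e_i$ in the factor $s$. Let $e_{i,s}^{(p)}$ denote $e_i^{(p)}$ acting in the factor $s$.

\begin{lemma}\label{lemma:d1}
One has $\opH^\bullet(C,d_0)\cong\opH^\bullet(\bH_1,k)=\opH^\bullet(H_1,k)^{\otimes r}$, compatibly with degrees. For $H=U$, the map induced on this space by $d_1$ is
\[
\partial x=\sum_{i\in I}\ \sum_{s\in\Z/r\Z}\xi_{i,s+1}\cup e_{i,s}^{(p)}x.
\]
\end{lemma}

\begin{proof}
The complex $(C,d_0)$ is the Hochschild complex of $k[\bH]$ with the action $(uf)(x)=f(F(u)^{-1}x)$. This module is $\ind_{\bH_1}^{\bH}k$, so restriction to $\bH_1$ followed by evaluation at $x=1$ gives the isomorphism. It respects cup products with classes in $\opH^\bullet(\bH,k)$.

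Right translation in $x$ commutes with $d_0$. For an $\bH$-module $N$, the space $(N\otimes k[\bH])^{\bH}$ consists of the maps $f:\bH\to N$ with $f(F(u)x)=uf(x)$. Evaluation at $1$ identifies it with $N^{\bH_1}$, and takes right translation by $F(g)$ to the action of $g$. The same then holds for the derived functors. So the derivation $R_{i,s+1}$ given by right translation along $e_i$ in the factor $s+1$ induces $e_{i,s}^{(p)}$ on $\opH^\bullet(\bH_1,k)$. Finally, $f_1(y,u)=\sum_{i,s}(R_{i,s}f)(y)\,\xi_{i,s}(u)$, and therefore $d_1c=\sum_{i,s}\xi_{i,s}\cup R_{i,s}c$.
\end{proof}

\begin{lemma}\label{lemma:leading}
For all $J$ and $n$ one has $\dim\opH^n(C_J,d)\leq\dim\opH^n(C_J,d_0)$. If $d_1$ induces an injective map on $\opH^n(C_J,d_0)$, then $\opH^n(C_J,d)=0$.
\end{lemma}

\begin{proof}
The increasing filtration of $C_J$ by height is exhaustive and bounded below, and its associated graded complex is $(C_J,d_0)$. This gives the inequality. Now let $c\in C_J^n$ be a nonzero cocycle. Write $c_m$ for its component of height $m$, and let $h$ be the largest height that occurs. The components of $dc=0$ in heights $h$ and $h-p+1$ read
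\[
d_0c_h=0,\qquad d_1c_h+d_0c_{h-p+1}=0.
\]
Under the injectivity hypothesis, $c_h=d_0b$ for some $b\in C_J^{n-1}$ of height $h$. Then $c-db$ involves only smaller heights, and $c$ is a coboundary by induction on $h$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:detection}}

\begin{proof}[Proof of Theorem \ref{theorem:detection}]
We may use coefficients in $k$. Take $H=U$. The complex for $U_J$ is $\bigoplus_{J'\subseteq J}C_{J'}$, and restriction to $U_J$ is the projection onto this summand. By Lemma \ref{lemma:Lang}, we must therefore show that $\opH^n(C_J,d)=0$ when $\abs{J}>n$.

For $n=1$, Theorem \ref{theorem:kernel}(a) and Lemma \ref{lemma:d1} give $\opH^1(C_J,d_0)=0$, and Lemma \ref{lemma:leading} applies.

Let $n=2$ and $\abs{J}\geq 3$, and let $x\in\opH^2(C_J,d_0)$ satisfy $\partial x=0$. A product of two classes in $\opH^1(U_1,k)$ does not have wide degree. By the K\"unneth formula, $x=\sum_sx_s$, where $x_s$ is a sum of classes of wide degree in the copy of $\opH^2(U_1,k)$ in the factor $s$. Then
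\[
0=\partial x=\sum_{i,s}\xi_{i,s+1}\cup e_{i,s}^{(p)}x_s.
\]
Suppose $r\geq 2$. The terms with index $s$ lie in the K\"unneth summand having $\opH^2$ in the factor $s$ and $\opH^1$ in the factor $s+1$. These summands are distinct, and the $\xi_{i,s+1}$ are linearly independent. Hence $e_{i,s}^{(p)}x_s=0$ for all $i$ and $s$, and $x=0$ by Theorem \ref{theorem:kernel}(b). If $r=1$, then $p=q>N_A$, and $x=0$ by Theorem \ref{theorem:kernel}(c). In both cases $\opH^2(C_J,d)=0$ by Lemma \ref{lemma:leading}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:CSP}}\label{subsection:proofCSP}

We need the following known fact, and include its short proof. For a real root $\alpha$, write $X_\alpha=\{x_\alpha(t):t\in\Fq\}$ for the root group in the minimal Kac--Moody group. If $\abs{J}\leq 2$, then all roots in $Q_J$ are real, so $U_J(\Fq)\subseteq U^+$.

\begin{lemma}\label{lemma:generation}
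If $p>M_A$, then the groups $X_{\alpha_i}$, $i\in I$, generate $U^+$.
\end{lemma}

\begin{proof}
For $\abs{J}\leq 2$, the finite $p$-group $U_J(\Fq)$ is generated by its simple root groups, by the case $n=1$ of Theorem \ref{theorem:detection} for the submatrix indexed by $J$. Let $\alpha=w\alpha_i$ be a positive real root, and use induction on $\ell(w)$. If $w\neq 1$, choose $j$ with $\ell(ws_j)<\ell(w)$. Then $j\neq i$. Put $J=\{i,j\}$, and let $w'$ be the shortest element of $w\langle s_i,s_j\rangle$. Then $\ell(w')<\ell(w)$, and $w'$ preserves the signs of the roots in $Q_J$. So $\alpha=w'\delta$ for a positive root $\delta\in Q_J$. Conjugating $X_\delta\subseteq\langle X_{\alpha_i},X_{\alpha_j}\rangle$ by a representative of $w'$ gives $X_\alpha\subseteq\langle X_{w'\alpha_i},X_{w'\alpha_j}\rangle$, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:CSP}]
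For $\abs{J}\leq 2$, the inclusion $U_J(\Fq)\to U(\Fq)$ factors through $\theta$. By Theorem \ref{theorem:detection}, the map $\theta^*$ is injective on $\opH^1(-,\Fp)$ and on $\opH^2(-,\Fp)$. Injectivity on $\opH^1$ implies that $\theta$ is surjective, since both groups are pro-$p$.

By Lemma \ref{lemma:generation}, a homomorphism $U^+\to\Fp$ is determined by its restrictions to the $X_{\alpha_i}$. Every choice of such restrictions arises from the quotient $U(\Fq)\to\prod_iX_{\alpha_i}$. So $\theta^*$ is bijective on $\opH^1$.

We finish as in Stallings' argument \cite{Sta}. Let $K=\ker\theta$. The exact sequence
\[
\opH^1(U(\Fq),\Fp)\to\opH^1(\wh{U},\Fp)\to\opH^1(K,\Fp)^{U(\Fq)}\to\opH^2(U(\Fq),\Fp)\to\opH^2(\wh{U},\Fp)
\]
shows that $\opH^1(K,\Fp)^{U(\Fq)}=0$. A pro-$p$ group has a nonzero fixed vector in every nonzero discrete module over $\Fp$. Hence $\opH^1(K,\Fp)=0$, and $K=1$.
\end{proof}

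\section{Counterexamples over small prime fields}\label{section:small}

In Sections \ref{subsection:extension} and \ref{subsection:prooffailure}, let $I=\{1,2,3,4\}$, $A=A(a,b,c)$, and $q=p=(c+1)a+b$. Then $p>\max(a,b,c)=M_A$ and $p>c+1$. We will construct a nonsplit central extension of $U(\Fp)$ that splits over $U^+$.

\subsection{An extension of \texorpdfstring{$U$}{U}}\label{subsection:extension}

Put $\gamma=\gamma_{12}=(c+1)\alpha_1+\alpha_2$ and $J=\{3,4\}$. The derived group of $G_J$ is $SL_3$, and
\[
\langle\gamma,\alpha_3^\vee\rangle=-p,\qquad\langle\gamma,\alpha_4^\vee\rangle=-1.
\]
Let $L$ be the simple $G_J$-module of lowest weight $\gamma$, inflated to $P_J$, and let $\varepsilon:L\to k_\gamma$ be the $B$-equivariant projection onto the lowest weight space. By Steinberg's tensor product theorem, $L$ is the space of $3\times 3$ matrices, on which $g\in SL_3$ acts by $Y\mapsto gY\Fr(g)^{-1}$. The matrix unit $E_{31}$ has weight $\gamma$. Note that the trace is invariant under $SL_3(\Fp)$, and hence under $U(\Fp)$.

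\begin{lemma}\label{lemma:diagonal}
If $\nu$ is the weight of a diagonal matrix unit, then $w\nu\in Q_+\setminus\{0\}$ for all $w\in W$.
\end{lemma}

\begin{proof}
The three weights are conjugate under the Weyl group of $G_J$, and $E_{11}$ has weight $\nu=\gamma+\alpha_3+\alpha_4$. Since $\langle\nu,\alpha_1^\vee\rangle=c+1$, we have $s_1\nu=\alpha_2+\alpha_3+\alpha_4$. The pairings of this element with the four simple coroots are $-c-1$, $0$, $1-b$, and $0$. None of them is positive, so $ws_1\nu-s_1\nu\in Q_+$ for all $w\in W$ by \cite[Proposition 3.12]{Kac}.
\end{proof}

\begin{lemma}\label{lemma:cocycle}
There is a normalized $T$-equivariant $2$-cocycle $\psi:U\times U\to L$, defined over $\Fp$, such that $\varepsilon\circ\psi$ restricts to a nonzero class in $\opH^2(U_1,k)$.
\end{lemma}

\begin{proof}
All coefficients of $\gamma$ are less than $p$. So $D$, $\Dist(U_1)$, and the enveloping algebra of $\fn_{\{1,2\}}$ agree in the degrees $\beta$ with $\gamma-\beta\in Q_+$. By the proof of Lemma \ref{lemma:ranktwo}, the only defining relation in these degrees is the Serre relation of degree $\gamma$. Thus restriction $\opH^2(U,k)_\gamma\to\opH^2(U_1,k)_\gamma$ is an isomorphism of nonzero spaces. Everything here is defined over $\Fp$, so it suffices to show that $\varepsilon$ induces a surjection $\opH^2(B,L)\to\opH^2(B,k_\gamma)$.

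Let $\nabla=\ind_B^{P_J}k_\gamma$. Its socle is $L$, and the evaluation map $\nabla\to k_\gamma$ extends $\varepsilon$. By Kempf's vanishing theorem and \cite[I.4.5]{Jan}, the composite
\[
\opH^2(P_J,\nabla)\to\opH^2(B,\nabla)\to\opH^2(B,k_\gamma)
\]
is an isomorphism, so the second arrow is onto. Every weight of $\nabla/L$ is the sum of $\gamma$ and a nonzero element of $Q_J\cap Q_+$, and is therefore wide. Theorem \ref{theorem:scheme} gives $\opH^2(B,\nabla/L)=0$, so $\opH^2(B,L)\to\opH^2(B,\nabla)$ is onto as well.
\end{proof}

Let $H=L\times U$, with the product $(Y,u)(Y',u')=(Y+uY'+\psi(u,u'),uu')$. This is a graded unipotent group, and an extension of $U$ by the vector group $L$. Let $E$ be the quotient of $H(\Fp)$ by the normal subgroup of matrices of trace zero in $L(\Fp)$. We obtain a central extension of pro-$p$ groups
\begin{equation}\label{eq:extension}
0\to\Fp\to E\to U(\Fp)\to 1.
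\end{equation}

\begin{lemma}\label{lemma:nonsplit}
The extension \eqref{eq:extension} has no continuous splitting.
\end{lemma}

\begin{proof}
Consider the exact sequence $0\to\opH^1(U_1,k)\to\opH^1(H_1,k)\to L^*$, where $L^*$ is the first cohomology of the Frobenius kernel of $L$. The image of the last map is a $U$-submodule. If it is nonzero, then it contains $(L^*)^U=k\varepsilon$, so $\varepsilon$ extends to a homomorphism $f:H_1\to\mathbb{G}_a$. Then
\[
\varepsilon(\psi(u,u'))=f(0,u)+f(0,u')-f(0,uu')
\]
on $U_1\times U_1$, contrary to Lemma \ref{lemma:cocycle}. Hence $\dim\opH^1(H_1,k)=4$ by Theorem \ref{theorem:kernel}(a).

Lemmas \ref{lemma:Lang}--\ref{lemma:leading} with $r=1$ now give $\dim\opH^1(H(\Fp),k)\leq 4$, and so $\dim\opH^1(E,k)\leq 4$. A splitting would give $E\cong\Fp\times U(\Fp)$, which has $(\Fp)^5$ as a quotient.
\end{proof}

\subsection{Proofs of Theorem \ref{theorem:failure} and Corollary \ref{corollary:sharp}}\label{subsection:prooffailure}

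Two positive real roots form a \emph{prenilpotent pair} if some $w\in W$ makes both of them negative. By a theorem of Tits \cite{Tits86} (see also \cite[Theorem 8.85]{AB}), the group $U^+$ is presented by the generators $x_\alpha(t)$, for positive real roots $\alpha$ and $t\in\Fp$, and the relations
\begin{equation}\label{eq:Steinberg}
x_\alpha(s)x_\alpha(t)=x_\alpha(s+t),\qquad
[x_\alpha(s),x_\beta(t)]=\prod_{m,n\geq 1}x_{m\alpha+n\beta}(C^{\alpha\beta}_{mn}s^mt^n).
\end{equation}
Here $\{\alpha,\beta\}$ runs through the prenilpotent pairs of distinct roots, the product is over the real roots $m\alpha+n\beta$ in a fixed order, and the $C^{\alpha\beta}_{mn}$ are integers. These relations also hold in $U$ as identities between morphisms $\mathbb{A}^2\to U$.

\begin{proof}[Proof of Theorem \ref{theorem:failure}]
The map $\theta$ is surjective by the case $n=1$ of Theorem \ref{theorem:detection}.

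Put $\tilde x_\alpha(t)=(0,x_\alpha(t))\in H$. Substitute these lifts into one of the relators from \eqref{eq:Steinberg}, taking $\beta=\alpha$ for a relator of the first kind. The result is a morphism $\rho:\mathbb{A}^2\to L$. It is $T$-equivariant when $T$ acts on the coordinates $s,t$ through $\alpha,\beta$. So the coefficient of $s^mt^n$ in $\rho$ has weight $m\alpha+n\beta$. Some $w\in W$ sends all of these weights into $-Q_+$. By Lemma \ref{lemma:diagonal}, the matrix $\rho(s,t)$ has zero diagonal, and hence trace zero.

The images in $E$ of the elements $\tilde x_\alpha(t)$, $t\in\Fp$, therefore satisfy \eqref{eq:Steinberg}. They define a homomorphism $U^+\to E$ lifting the inclusion $U^+\subseteq U(\Fp)$. Since $E$ is a pro-$p$ group, this extends to a continuous homomorphism $\wh{U}\to E$ lifting $\theta$. If $\theta$ were injective, it would be an isomorphism of pro-$p$ groups, and \eqref{eq:extension} would split. This contradicts Lemma \ref{lemma:nonsplit}.
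\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:sharp}]
If $q\geq(M+1)^2$ and $M_A\leq M$, then $q>N_A$, and Theorem \ref{theorem:CSP} applies. If $q<(M+1)^2$, then $q=p$, because $p\geq M+1$. The possible primes are $2,3$ for $M=1$; $3,5,7$ for $M=2$; and $5,7,11,13$ for $M=3$. For each of them, Table \ref{table:failure} gives a matrix with $M_A\leq M$ that satisfies the hypothesis of Theorem \ref{theorem:failure}.
\end{proof}

\subsection{Open questions}\label{subsection:open}

Our arguments leave three questions unanswered.
\begin{itemize}
\item For $M_A<p\leq N_A$, exactly which $2$-spherical matrices make $\theta$ injective over $\Fp$? We do not know the answer for $E_{10}$ over $\F_2$.
\item In Theorem \ref{theorem:failure} we exhibit only a quotient of $\ker\theta$ of order $p$. What is the full kernel?
\item If $A$ is $2$-spherical and $p\leq M_A$, so that $p\in\{2,3\}$, is $\theta$ injective for all sufficiently large $q$? Theorem \ref{theorem:scheme} and the complex of Section \ref{subsection:complex} remain available, but Lemma \ref{lemma:ranktwo}(a) fails.
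\end{itemize}

\end{document}
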